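\documentclass[10pt]{amsart}

\title{Sharp exceptional set estimates for visible parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{T1}{Theorem~\ref{thm:ae}}
\newtheorem*{T2}{Theorem~\ref{thm:main}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\begin{document}

\begin{abstract}
We determine from how many directions a compact set in $\R^n$ can have a large visible part. If the set has packing dimension $t$, then the directions in which its visible part has Hausdorff dimension at least $v$ form a set of Hausdorff dimension at most $2(n-1)+t-2v$. This value is attained for all admissible $n$, $t$ and $v$. It follows that for $t\geq n-1$ almost every visible part has dimension at most $(t+n-1)/2$, and we show that for every $t\in(n-1,n)$ this is optimal even among Ahlfors regular sets. The upper bound is proved with Kolmogorov complexity, by measuring the information that a visible point shares with its line of sight.
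\end{abstract}

\maketitle

\section{Introduction}

Let $E\subseteq\R^n$ be compact, where $n\geq2$, and let $e\in S^{n-1}$. The \emph{visible part} of $E$ in the direction $e$ is
\[
\Vis_e(E)=\{z\in E: z+\lambda e\notin E\text{ for all }\lambda>0\}.
\]
It has the same projection onto $e^\perp$ as $E$. The Marstrand--Mattila projection theorem therefore gives
\[
\dim_H\Vis_e(E)\geq\min\{\dim_H E,\,n-1\}
\]
for almost every $e$, and the visibility conjecture predicted equality; see \cite{JJMO} and \cite[Problem 11]{Mat04}. Orponen \cite{OrpVis} proved the almost sure upper bound $n-\frac1{50n}$, which D\k{a}browski \cite{Dab} lowered to $n-\frac16$. In 2026 Orponen \cite{Orp26} disproved the conjecture with a planar set whose visible parts have dimension $\frac32$ in all directions. Orponen and Rutar showed that $\frac32$ is the correct almost sure bound in the plane (see the accounts in \cite{HJL,LT}), and He, Jian and Liang \cite{HJL} deduced the bound $n-\frac12$ in $\R^n$.

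Our first result takes the size of $E$ into account. The case $t=n$ is the theorem just quoted.

\begin{thm}\label{thm:ae}
Let $E\subseteq\R^n$ be compact with $\dim_PE=t\geq n-1$. Then for almost every $e\in S^{n-1}$,
\[
\dim_H\Vis_e(E)\leq\frac{t+n-1}{2}.
\]
\end{thm}

D\k{a}browski \cite{Dab} raised the question of whether typical visible parts have strictly smaller dimension than $E$ when $\dim_HE>n-1$, and proved this for Ahlfors regular sets. Theorem \ref{thm:ae} gives it whenever the Hausdorff and packing dimensions of $E$ agree.

The main subject of this paper is the finer problem of the exceptional directions. Define
\[
\mathcal E_v(E)=\{e\in S^{n-1}:\dim_H\Vis_e(E)\geq v\}.
\]
Davies and Fast \cite{DF} constructed a two-dimensional planar set which is entirely visible from a residual set of directions. By Orponen's slicing theorem \cite{OrpSlice}, a planar set of dimension $t>1$ can be entirely visible only from a set of directions of dimension at most $2-t$. We know of no earlier sharp estimate between this extreme and the almost everywhere statements. The next two theorems solve the problem in every dimension.

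\begin{thm}\label{thm:main}
Let $E\subseteq\R^n$ be compact with $\dim_PE=t$, and let $v\leq t$. Then
\[
\dim_H\mathcal E_v(E)\leq 2(n-1)+t-2v.
\]
\end{thm}

\begin{thm}\label{thm:sharp}
Let $n-1<t\leq n$ and $\frac{t+n-1}{2}\leq v\leq t$. There is a compact set $E\subseteq\R^n$ with $\dim_PE=t$ and
\[
\dim_H\mathcal E_v(E)=2(n-1)+t-2v.
\]
\end{thm}

For smaller $v$ the bound exceeds $n-1$, and for larger $v$ the set $\mathcal E_v(E)$ is empty. For example, among all compact planar sets the largest possible value of $\dim_H\mathcal E_v(E)$ is $4-2v$ when $\frac32\leq v\leq2$.

The sets in Theorem \ref{thm:sharp} need not be regular, and one might expect regular sets to behave better. Recall that $E$ is \emph{Ahlfors $t$-regular} if it carries a measure with $\mu(B(z,r))\asymp r^t$ for $z\in E$ and $0<r\leq1$. For such sets D\k{a}browski \cite{Dab} proved the almost sure bound $t-c(t-n+1)$ with $c=1-\sqrt6/3\approx0.18$. Li and Taylor \cite{LT} recently improved the planar estimate, and they record the question of whether the visibility conjecture survives in this class. Theorem \ref{thm:ae} gives $c=\frac12$, and this is the truth for every $t\in(n-1,n)$.

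\begin{thm}\label{thm:regular}
Let $n-1<t<n$ and $v<\frac{t+n-1}2$. There is a compact Ahlfors $t$-regular set $E\subseteq\R^n$ such that $\dim_H\Vis_e(E)\geq v$ for every $e\in S^{n-1}$.
\end{thm}

The proof of Theorem \ref{thm:main} follows the effective approach to exceptional sets of Fiedler and Jing \cite{FJ}, which builds on work of Lutz and Stull \cite{LS24} and Stull \cite{Stu}. One picks an exceptional direction of high complexity and then a point of high complexity, and plays an enumeration lemma against a geometric lemma about pairs of points in one fiber. In \cite{FJ}, an optimal oracle supplies a point whose complexity is lowered neither by the direction nor by auxiliary oracles. A visible part moves with the direction, so here the direction may know a great deal about the point. We keep the insensitivity to auxiliary oracles, which we obtain by passing along an increasing sequence of them, and we estimate the information shared by the point and its line of sight. Visibility forces this quantity to be large, while the packing dimension forces it to be small.

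The comparison of incidence counts at two scales that we use is a form of the high-low method. It goes back to Roth \cite{Roth} and Guth, Solomon and Wang \cite{GSW}, and Cohen, Pohoata and Zakharov \cite{CPZ} developed it for incidence lower bounds. Related $L^2$ estimates for lines which miss a set are central to \cite{OrpVis,Dab}. After some preliminaries we prove the two lemmas and the main theorem. The last two sections contain the examples.

\section{Preliminaries}

\subsection{Effective dimension}
Logarithms are to base $2$, and $\N$ contains $0$. Let $\D_r$ be the family of half-open dyadic cubes of side $2^{-r}$ in the Euclidean space at hand, and let $Q_r(u)$ be the one containing $u$. We write $K^A(\sigma\mid\tau)$ for prefix-free Kolmogorov complexity relative to an oracle $A$. For a point $u$, set
\[
K_r^A(u)=K^A(Q_r(u)),\qquad \dim^A(u)=\liminf_{r\to\infty}\frac{K^A_r(u)}r,\qquad \Dim^A(u)=\limsup_{r\to\infty}\frac{K^A_r(u)}r.
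\]
This differs from the usual definition of $K_r^A(u)$ by $O(\log r)$ \cite{LS20}. We use the following standard facts; see \cite{LV,LS20}. In the first three, $u\in\R^k$ and $w$ are fixed points, $\rho\leq r$, and errors of size $O(\log r)$ are suppressed.
\begin{enumerate}[label=(K\arabic*)]
\item Symmetry of information:
\begin{align*}
K^A_r(u,w)&=K^A_r(w)+K^A(Q_r(u)\mid Q_r(w)),\\
K_r^A(u)&=K^A_\rho(u)+K^A(Q_r(u)\mid Q_\rho(u)).
\end{align*}
\item $K^A_\rho(u)\leq K^A_r(u)\leq K^A_\rho(u)+k(r-\rho)$.
\item $K_r^{A,w}(u)\leq K^A(Q_r(u)\mid Q_r(w))$, and $K^B_r(u)\leq K^A_r(u)$ if $B$ computes $A$.
\item At most $2^a$ strings $\sigma$ satisfy $K^A(\sigma\mid\tau)\leq a$. If $\sigma$ is the $N$th entry of a list produced from $A$ and $\tau$ by a fixed algorithm, then $K^A(\sigma\mid\tau)\leq\log N+O(\log\log(N+3))$.
\end{enumerate}

Classical dimensions are recovered through the point-to-set principle.

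\begin{thm}[J. Lutz and N. Lutz \cite{LL}]\label{thm:pts}
For every nonempty $F\subseteq\R^k$,
\[
\dim_HF=\min_{A\subseteq\N}\sup_{u\in F}\dim^A(u)\qquad\text{and}\qquad\dim_PF=\min_{A\subseteq\N}\sup_{u\in F}\Dim^A(u).
\]
\end{thm}

\subsection{Lines and measures}
Put $d=n-1$ and write points of $\R^n$ as $z=(x,y)\in\R\times\R^d$. We identify the line $y=x\theta+b$ with the point $\ell=(\theta,b)\in\R^{2d}$. We write $\Vis_\theta(E)$ for the visible part in the direction of $(1,\theta)$. Let $\mathcal T_\rho$ be the family of cubes of $\D_\rho$ contained in $[-4,4)^{2d}$. These cover all lines which meet $[0,1]^n$ and have slope in $[-1,1]^d$.

We need Frostman's lemma with arbitrary weights. The usual proof \cite[Theorem 8.8]{Mat95} applies, and we recall it.

\begin{lem}\label{lem:frostman}
Let $F\subseteq\R^n$ be compact, $r\in\N$, $h:\N\to\R$ and $M>0$. At least one of the following holds.
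\begin{enumerate}[label=(\roman*)]
\item $F$ carries a measure $\mu$ of mass $M$ with $\mu(Q)\leq2^{-h(\rho)}$ for all $\rho\geq r$ and $Q\in\D_\rho$.
\item $F$ has a finite cover by cubes $Q_k\in\D_{\rho_k}$ meeting $F$, with $\rho_k\geq r$ and $\sum_k2^{-h(\rho_k)}\leq3^nM$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N\geq r$, put mass $2^{-h(N)}$ at one point of $F$ in each cube of $\D_N$ meeting $F$. For $\rho=N-1,\dots,r$ in turn, scale the measure down to mass $2^{-h(\rho)}$ in each cube of $\D_\rho$ where it exceeds this value. The maximal cubes in which equality holds at the end are disjoint and cover $F$. So if (ii) fails, the resulting measure has mass greater than $3^nM$ for every $N$. A weak limit has mass at least $3^nM$ and gives mass at most $3^n2^{-h(\rho)}$ to each cube of $\D_\rho$, $\rho\geq r$. Normalizing it gives (i).
\end{proof}

\section{Geometric lemma}

Fix a smooth, compactly supported $\varphi\geq0$ on $\R^d$ with $\varphi\geq1$ on $[-5,5]^d$. For a finite measure $\mu$ on $[0,1]^n$, define
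\[
X_\rho\mu(\theta,b)=2^{d\rho}\int\varphi\bigl(2^\rho(y-x\theta-b)\bigr)\,d\mu(x,y).
\]
This is the normalized mass of the $2^{-\rho}$-tube around a line. Let $Y_0\mu=X_0\mu$, and let $Y_\rho\mu=X_\rho\mu-X_{\rho-1}\mu$ for $\rho\geq1$.

The lemma says that $Y_\rho\mu$ is large on few tubes. As in the geometric lemma of \cite{FJ}, the reason is that two points on a line determine its direction, with an accuracy governed by their distance. Here there is also cancellation, which makes distant pairs negligible. This is a version of the high-low inequality of \cite{CPZ}.

\begin{lem}\label{lem:geometric}
For every finite measure $\mu$ on $[0,1]^n$ and every $\rho\in\N$,
\[
\sum_{T\in\mathcal T_\rho}\sup_T|Y_\rho\mu|^2\lesssim 2^{3d\rho}\sum_{Q\in\D_\rho}\mu(Q)^2,
\]
with a constant depending only on $n$ and $\varphi$.
\end{lem}

\begin{proof}
The case $\rho=0$ is trivial, so let $\rho\geq1$. Then $Y_\rho\mu$ is given by the formula for $X_\rho\mu$ with $\varphi$ replaced by $\varphi-2^{-d}\varphi(\cdot/2)$, which has integral zero. Hence each rescaled derivative $2^{-\rho|\iota|}\partial^\iota Y_\rho\mu$ has the form
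\[
f(\theta,b)=2^{d\rho}\int\psi\bigl(2^\rho(y-x\theta-b)\bigr)x^k\,d\mu(x,y),
\]
where $\psi$ is smooth, compactly supported and has integral zero. Apply the Sobolev inequality on each cube $T$, using derivatives of order at most $d+1$. Since $T$ has volume $2^{-2d\rho}$, it suffices to prove
\begin{equation}\label{eq:L2}
\iint|f(\theta,b)|^2w(\theta)\,db\,d\theta\lesssim2^{d\rho}\sum_{Q\in\D_\rho}\mu(Q)^2,
\end{equation}
where $w\geq0$ is a fixed smooth, compactly supported function equal to $1$ on $[-4,4]^d$.

Let $\Psi(u)=\int\psi(u+u')\psi(u')\,du'$. Expanding the square and integrating in $b$ bounds the left side of \eqref{eq:L2} by $\iint|G(z-z')|\,d\mu(z)\,d\mu(z')$, where
\[
G(x,y)=2^{d\rho}\int\Psi\bigl(2^\rho(y-x\theta)\bigr)w(\theta)\,d\theta.
\]
We have $|G|\lesssim2^{d\rho}$, and $G$ vanishes unless $|y|\lesssim|x|+2^{-\rho}$. The function $\Psi$ is even and has integral zero, so it annihilates affine functions. For $|x|\geq2^{-\rho}$, a change of variables and Taylor's theorem therefore give
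\[
|G(x,y)|=|x|^{-d}\left|\int\Psi(u)\,w\Bigl(\frac yx-\frac{u}{2^\rho x}\Bigr)du\right|\lesssim|x|^{-d}(2^\rho|x|)^{-2}.
\]
Altogether $|G(z)|\lesssim2^{d\rho}(1+2^\rho|z|)^{-n-1}$. Now split the double integral into pairs of cubes and use $2\mu(Q)\mu(Q')\leq\mu(Q)^2+\mu(Q')^2$. Since $\sum_{k\in\Z^n}(1+|k|)^{-n-1}<\infty$, this proves \eqref{eq:L2}.
\end{proof}

\section{Enumeration lemma}

Suppose that $z$ is visible along $\ell$. We can locate $z$ on $\ell$ by listing, from front to back, the cubes along $\ell$ that resemble $Q_r(z)$. If $z$ is complex given $\ell$, then many such cubes lie in front of $z$. They carry a measure which is large near $\ell$ at precision $r$, but whose support misses $\ell$. A second enumeration shows that this discrepancy can only occur at precisions where $\ell$ is simple.

A \emph{datum} is a triple $\pi=(r,m,h)$, where $r,m\in\N$ and $h:\N\to\Q$ satisfies $h(0)=0$ and consists of finitely many affine pieces with rational coefficients. Let $|\pi|$ be the number of bits needed to write $\pi$ down, and put
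\[
\err(\rho)=C\bigl(|\pi|+\log(2+r+\rho)\bigr),
\]
where $C$ is a sufficiently large constant. In the application, $h$ will approximate the complexity of $z$.

\begin{lem}\label{lem:enumeration}
Let $E\subseteq[0,1]^n$ be compact and let $A$ be an oracle. There is an oracle $A^+$, which computes $A$, with the following property. Let $\theta\in[-1,1]^d$ and $z\in\Vis_\theta(E)$, and let $\ell$ be the line through $z$ with slope $\theta$. Suppose that the datum $(r,m,h)$ satisfies
\begin{enumerate}
\item $K^A(Q_r(z)\mid Q_\rho(z))\leq h(r)-h(\rho)+m$ for all $\rho\leq r$;
\item $K_\rho^{A^+}(z)-K_r^{A^+}(z)>h(\rho)-h(r)-m+\err(\rho)$ for all $\rho\geq r$;
\item $K^{A^+}(Q_r(z)\mid Q_r(\ell))>\err(r)$.
\end{enumerate}
Then there is a finite measure $\mu$ on $E$ such that
\begin{enumerate}[label=(\alph*)]
\item $X_\rho\mu(\ell)=0$ for all sufficiently large $\rho$;
\item $\log X_r\mu(\ell)\geq dr+K^{A^+}(Q_r(z)\mid Q_r(\ell))-h(r)-m-\err(r)$;
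\item $2\log|Y_\rho\mu(\ell)|\leq3d\rho-K^{A^+}_\rho(\ell)-h(\rho)+\err(\rho)$ for all $\rho\in\N$.
\end{enumerate}
\end{lem}

\begin{proof}
We first define $A^+$. Given a datum, let $\mathcal P$ consist of the cubes $Q\in\D_r$ with the following two properties.
\begin{enumerate}[label=(P\arabic*)]
\item $K^A(Q\mid Q')\leq h(r)-h(\rho)+m$ whenever $Q\subseteq Q'\in\D_\rho$ and $0\leq\rho\leq r$.
\item $E\cap\overline Q$ carries a measure $\mu_Q$ of mass $2^{-h(r)-m}$ with $\mu_Q(Q')\leq2^{-h(\rho)}$ for all $\rho\geq r$ and $Q'\in\D_\rho$.
\end{enumerate}
Fix these measures and let $\nu=\sum_{Q\in\mathcal P}\mu_Q$. Then
\begin{equation}\label{eq:nu}
\nu(Q')\leq3^n2^{-h(\rho)}\qquad\text{for all }\rho\in\N,\ Q'\in\D_\rho.
\end{equation}
For $\rho\geq r$ this follows from (P2), and for $\rho<r$ from (P1) and (K4). In particular, $\nu$ has mass $O(1)$.

For a dyadic interval $J$ of length between $2^{-r}$ and $1$, let $\nu_J$ be the sum of the $\mu_Q$ over those $Q\in\mathcal P$ with $Q\subseteq J\times\R^d$. Give each $T\in\mathcal T_\rho$ the score
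\[
S(T)=\sum_J\sup_T|Y_\rho\nu_J|^2.
\]
The measures $\nu_J$ with $J$ of one given length add up to $\nu$. So Lemma \ref{lem:geometric} and \eqref{eq:nu} yield
\begin{equation}\label{eq:score}
\sum_{T\in\mathcal T_\rho}S(T)\lesssim(r+1)2^{3d\rho}\sum_{Q'\in\D_\rho}\nu(Q')^2\lesssim(r+1)2^{3d\rho-h(\rho)}.
\end{equation}
Let $A^+$ encode $A$ and, for each of the countably many data, the following:
\begin{itemize}
\item for each $Q\in\D_r$ failing (P2), a cover of $E\cap\overline Q$ as in Lemma \ref{lem:frostman}(ii), with $M=2^{-h(r)-m}$;
\item for each $T\in\mathcal T_r$, the list $\mathcal P_T$ of cubes of $\mathcal P$ meeting some line of $T$, in order of decreasing first coordinate;
\item for each $\rho$, a list of $\mathcal T_\rho$ in order of decreasing score.
\end{itemize}

Now let $z=(x,y)$, $\ell=(\theta,b)$ and the datum be as in the statement. We claim that $Q_r(z)\in\mathcal P$. Property (P1) is assumption (1). If (P2) failed, then for some $\rho\geq r$ the recorded cover would contain $Q_\rho(z)$. That cover has at most $3^n2^{h(\rho)-h(r)-m}$ cubes in $\D_\rho$. Describing $\pi$, $\rho$, $Q_r(z)$ and the position of $Q_\rho(z)$ among them would give
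\[
K^{A^+}_\rho(z)\leq K^{A^+}_r(z)+h(\rho)-h(r)-m+\err(\rho),
\]
contrary to (2).

Let $x^*$ be the least multiple of $2^{-r}$ strictly greater than $x$. Let $\mu$ be the sum of the $\mu_Q$ over those $Q\in\mathcal P$ contained in $[x^*,\infty)\times\R^d$. Its support is a compact subset of $E$ on which the first coordinate exceeds $x$. Since $z$ is visible, this support is disjoint from $\ell$, and (a) follows.

For (b), let $T=Q_r(\ell)$. Every point $(x',y')$ in the closure of a cube of $\mathcal P_T$ satisfies $\|y'-x'\theta-b\|_\infty\leq5\cdot2^{-r}$. Suppose that $N$ of these cubes lie in $[x^*,\infty)\times\R^d$. Then
\[
X_r\mu(\ell)\geq N\,2^{dr-h(r)-m}.
\]
Only $O(1)$ cubes of $\mathcal P_T$ share a first coordinate, so $Q_r(z)$ is among the first $N+O(1)$ entries of $\mathcal P_T$. By (K4),
\[
K^{A^+}(Q_r(z)\mid T)\leq\log(N+1)+O(|\pi|+\log(2+r)).
\]
Assumption (3) now shows that $N\geq1$, and the last two displays give (b).

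For (c), let $T=Q_\rho(\ell)$. The measure $\mu$ is a sum of at most $r+2$ of the measures $\nu_J$, so
\[
|Y_\rho\mu(\ell)|^2\leq(r+2)S(T).
\]
We may assume that $S(T)>0$. By \eqref{eq:score}, the position of $T$ in the list of $\mathcal T_\rho$ is $O\bigl((r+1)2^{3d\rho-h(\rho)}/S(T)\bigr)$. This list depends on $\pi$ and $\rho$, but not on $x^*$. Hence
\[
K^{A^+}_\rho(\ell)\leq3d\rho-h(\rho)-\log S(T)+O(|\pi|+\log(2+r+\rho)),
\]
and (c) follows.
\end{proof}

\section{Proof of main theorem}

We first prove a statement about individual visible points, from which the classical theorems follow by the point-to-set principle.

\begin{thm}\label{thm:effective}
Let $E\subseteq[0,1]^n$ be compact and let $A_0$ be an oracle. Define $A_{i+1}=A_i^+$, and let $A$ be the join of all the $A_i$. If $\theta\in[-1,1]^d$ and $z\in\Vis_\theta(E)$, then
\[
\dim^A(\theta)+2\dim^{A,\theta}(z)\leq2d+\Dim^{A_0}(z).
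\]
\end{thm}

Complexities decrease along the sequence $A_i$, so after rescaling they eventually stabilize. This lets us verify the conditions of Lemma \ref{lem:enumeration}. We then use its conclusion twice. Summing over the precisions below $r$ bounds the complexity of the line of sight from below. Summing over the precisions above $r$, where visibility enters, gives the theorem.

\begin{proof}
Let $\ell$ be the line through $z$ with slope $\theta$, and put $s=\dim^A(\theta)$ and $t=\Dim^{A_0}(z)$. If the theorem fails, there is a rational $v<\dim^{A,\theta}(z)$ with
\[
\kappa:=s+2v-2d-t>0.
\]
Since $v<t$ and $s\leq d$, we have $v>d$ and
\begin{equation}\label{eq:gamma}
\gamma:=s+v-2d>t-v>0.
\end{equation}

\medskip\noindent\emph{Step 1: limiting profiles.}
Take any sequence of integers $R\to\infty$. By (K2) and a diagonal argument, it has a subsequence along which, for every $i$, the functions
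\[
\frac{K^{A_i}_{\lfloor\alpha R\rfloor}(z)}R,\qquad\frac{K^{A_i}_{\lfloor\alpha R\rfloor}(\ell)}R,\qquad\frac{K^{A_i}_{\lfloor\alpha R\rfloor}(z,\theta)}R
\]
of $\alpha\geq0$ converge locally uniformly. Call the limits $p_i$, $l_i$ and $j_i$. They vanish at $0$, are $2n$-Lipschitz, and are nonincreasing in $i$ by (K3). So they converge locally uniformly to functions $p$, $l$ and $j$.

For each $i$ and all large $r$, the facts (K1)--(K3) give
\[
K_r^{A_i}(z,\theta)\geq K_r^{A_i}(\theta)+vr,\qquad K_r^{A_i}(\ell)\leq K_r^{A_i}(\theta)+dr+O(\log r).
\]
Consequently,
\begin{equation}\label{eq:profiles}
j(\alpha)\geq(s+v)\alpha,\qquad j(\alpha)-l(\alpha)\geq(v-d)\alpha,\qquad p(\alpha)\leq t\alpha,
\end{equation}
and the same holds for $p_i,l_i,j_i$. Define
\[
\Delta(\alpha)=p(\alpha)+l(\alpha)-j(\alpha)-d\alpha,\qquad D(\alpha)=p(\alpha)+l(\alpha)-3d\alpha.
\]
Thus $\Delta$ is the mutual information of $z$ and $\ell$, less its value for a random incident pair. By \eqref{eq:profiles},
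\begin{equation}\label{eq:DeltaD}
\Delta(\alpha)\leq(t-v)\alpha,\qquad D(\alpha)\geq\Delta(\alpha)+\gamma\alpha.
\end{equation}

\medskip\noindent\emph{Step 2: applying the enumeration lemma.}
Fix $0<\alpha<\Gamma$ and $\ve>0$. Choose $i$ so that the profiles with indices $i$ and $i+1$ are within $\ve$ of their limits on $[0,\Gamma]$. For large $R$ in the subsequence, set $r=\lfloor\alpha R\rfloor$ and $m=\lceil7\ve R\rceil$. For $\rho\leq\Gamma R$, let $h$ be an integer-valued step function with $O_{\ve,\Gamma}(1)$ steps, such that $h(0)=0$ and $|h(\rho)-Rp(\rho/R)|\leq\ve R$. For $\rho>\Gamma R$, let $h(\rho)=v\rho$. This datum has $\err(\rho)=O(\log(R+\rho))$.

We check the assumptions of Lemma \ref{lem:enumeration} for the oracle $A_i$, when $R$ is large. For $\rho\leq\Gamma R$, both $K^{A_i}_\rho(z)$ and $K^{A_{i+1}}_\rho(z)$ are within $3\ve R$ of $h(\rho)$. With (K1) this gives (1), and it also gives (2) for $\rho\leq\Gamma R$. For larger $\rho$, assumption (2) holds because $\dim^{A_{i+1}}(z)>v$. Finally, by (K1),
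\[
K^{A_{i+1}}(Q_r(z)\mid Q_r(\ell))\geq R\bigl(j_{i+1}(\alpha)-l_{i+1}(\alpha)\bigr)-o(R),
\]
which gives (3) because $v>d$. The lemma provides a measure $\mu$ with
\begin{align}
X_r\mu(\ell)&\geq2^{-R\Delta(\alpha)-O(\ve R)},\label{eq:lower}\\
|Y_\rho\mu(\ell)|&\leq2^{-RD(\rho/R)/2+O(\ve R)}\qquad(\rho\leq\Gamma R),\label{eq:upper}
\end{align}
where the implied constants are absolute.

\medskip\noindent\emph{Step 3: precisions below $r$.}
Insert \eqref{eq:lower} and \eqref{eq:upper} into the identity $X_r\mu=\sum_{\rho\leq r}Y_\rho\mu$. Letting $R\to\infty$ and then $\ve\to0$, we obtain
\begin{equation}\label{eq:coarse}
2\Delta(\alpha)\geq\min_{0\leq\beta\leq\alpha}D(\beta)\qquad\text{for all }\alpha\geq0.
\end{equation}
Let $\beta$ attain this minimum. By \eqref{eq:DeltaD}, and by \eqref{eq:coarse} applied at $\beta$, we have $2D(\beta)\geq2\Delta(\beta)\geq D(\beta)$. So $D(\beta)\geq0$, and therefore $\Delta\geq0$ everywhere.

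In particular, $l_i(1)\geq l(1)\geq j(1)+d-p(1)\geq s+v+d-t$. The sequence in Step 1 was arbitrary, so
\begin{equation}\label{eq:line}
\dim^{A_i}(\ell)\geq s+v+d-t\qquad\text{for every }i.
\end{equation}

\medskip\noindent\emph{Step 4: precisions above $r$.}
Return to the setting of Step 2. For $\rho>\Gamma R$, conclusion (c) and \eqref{eq:line} give
\[
2\log|Y_\rho\mu(\ell)|\leq3d\rho-(s+v+d-t)\rho-v\rho+o(\rho)=-\kappa\rho+o(\rho).
\]
Hence $\sum_{\rho>\Gamma R}|Y_\rho\mu(\ell)|\leq2^{-\kappa\Gamma R/4}$ for large $R$. By conclusion (a),
\[
X_r\mu(\ell)=-\sum_{\rho>r}Y_\rho\mu(\ell).
\]
Use \eqref{eq:lower} and \eqref{eq:upper} again, and let $R\to\infty$, $\ve\to0$ and $\Gamma\to\infty$ in this order. The result is
\begin{equation}\label{eq:fine}
2\Delta(\alpha)\geq\inf_{\beta\geq\alpha}D(\beta)\qquad\text{for all }\alpha>0.
\end{equation}

Let $q=\inf_{\alpha>0}\Delta(\alpha)/\alpha$. By Step 3 and \eqref{eq:DeltaD}, we have $0\leq q\leq t-v$ and $D(\beta)\geq(q+\gamma)\beta$. So \eqref{eq:fine} implies $2q\geq q+\gamma$. Thus $\gamma\leq q\leq t-v$, which contradicts \eqref{eq:gamma}.
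\end{proof}

The exceptional set estimate now takes only a few lines.

\begin{T2}
Let $E\subseteq\R^n$ be compact with $\dim_PE=t$, and let $v\leq t$. Then $\dim_H\mathcal E_v(E)\leq 2(n-1)+t-2v$.
\end{T2}

\begin{proof}
Finitely many rotated copies of the set of directions of the vectors $(1,\theta)$, $\theta\in[-1,1]^d$, cover the sphere. After applying a similarity, it therefore suffices to assume $E\subseteq[0,1]^n$ and to bound the dimension of
\[
\Theta=\{\theta\in[-1,1]^d:\dim_H\Vis_\theta(E)\geq v\}.
\]
By Theorem \ref{thm:pts}, there is an oracle $A_0$ with $\Dim^{A_0}(z)\leq t$ for all $z\in E$. Let $A$ be as in Theorem \ref{thm:effective}. Given $\theta\in\Theta$ and $\ve>0$, Theorem \ref{thm:pts} provides $z\in\Vis_\theta(E)$ with $\dim^{A,\theta}(z)\geq v-\ve$. Hence $\dim^A(\theta)\leq2d+t-2v+2\ve$. Let $\ve\to0$ and apply Theorem \ref{thm:pts} to $\Theta$.
\end{proof}

The almost everywhere bound is a special case.

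\begin{T1}
Let $E\subseteq\R^n$ be compact with $\dim_PE=t\geq n-1$. Then $\dim_H\Vis_e(E)\leq(t+n-1)/2$ for almost every $e\in S^{n-1}$.
\end{T1}

\begin{proof}
For $v>(t+n-1)/2$, the set $\mathcal E_v(E)$ is empty or has dimension less than $n-1$. Take the union over all such rational $v$.
\end{proof}

\section{Sharpness of the exceptional set estimate}

Both of our examples are planar, and are lifted to $\R^n$ as follows. For compact $E\subseteq\R^2$, $\theta\in\R$ and $\theta'\in\R^{n-2}$,
\begin{equation}\label{eq:lift}
\Vis_{(\theta,\theta')}\bigl(E\times[0,1]^{n-2}\bigr)\supseteq\Vis_\theta(E)\times[0,1]^{n-2}.
\end{equation}
Taking this product adds $n-2$ to the dimensions of the set, of the visible subsets and of the set of slopes. Both theorems are compatible with this shift.

For $n=2$, the case $v=t=2$ of Theorem \ref{thm:sharp} is given by the example of \cite{DF}. So we fix $1<v<2$ and $v\leq t\leq\min\{2,2v-1\}$, and put
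\[
s=2+t-2v\in(0,1].
\]
At each stage of the construction we cut the set by a vertical line and make the lines of sight from the left half miss the right half. Meeting one such requirement at each of a sparse sequence of scales is a method of Keleti \cite{Kel} and M\'ath\'e \cite{Mathe}. The use of arithmetic structure to produce exceptional directions goes back to Kaufman and Mattila \cite{KM}.

For $m\geq m_0$, where $m_0$ is large, let
\[
W_m=2^{m^2},\qquad\delta_m=2^{-W_m},\qquad L_m=2^m,\qquad g_m=2(m+1)^2.
\]
Cut the binary positions $W_m<k\leq W_{m+1}-2W_m$ into consecutive blocks of length $L_m$. Let $C_m(N)\subseteq[0,\delta_m)$ be the set of sums of distinct powers $2^{-k}$ in which every $k$ is among the first $N$ positions of a block. Put
\[
M_m=\lfloor(1-s)L_m\rfloor,\qquad N_m=\lfloor(t-v)L_m\rfloor.
\]
Then $(v-1)L_m-2\leq M_m+N_m\leq(v-1)L_m$. We need one fact about products of these sets and one about quotients.

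\begin{lem}\label{lem:digits}
Let $m\geq m_0$.
\begin{enumerate}[label=(\roman*)]
\item If $N+N'\leq L_m-g_m$, $a\in\delta_m\Z+C_m(N)$ and $a'\in\delta_m\Z+C_m(N')$, then
\[
\dist(aa',2^{g_m}\delta_{m+1}\Z)\leq(W_{m+1}+2)\delta_{m+1}.
\]
\item There is a set $\Omega_m$ of measure at most $56\cdot2^{-(2-v)L_m}$ such that the following holds for $\omega\in[1,3]\setminus\Omega_m$. Let $\bar\omega=\delta_m\lfloor\omega/\delta_m\rfloor$. The quotients
\[
\frac{\bar\omega+u}{1+w},\qquad(u,w)\in C_m(M_m)\times C_m(N_m),
\]
lie within $5\delta_m$ of $\omega$. If two pairs first differ in the $j$th block, then their quotients are at distance between $\delta_m2^{-jL_m}$ and $5\delta_m2^{-(j-1)L_m}$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $m$ from $L_m$ and $g_m$.

(i) Let $V=W_{m+1}$, which is a multiple of $L$, and expand the product. The terms with a factor from $\delta_m\Z$ are multiples of $2^{W_m-V}$, and hence of $2^{g-V}$. The other terms are powers $2^{-k-k'}$, where $k+k'$ is congruent modulo $L$ to an element of $[2,L-g]$. So either $k+k'\leq V-g$ or $k+k'>V$. Terms of the first kind are multiples of $2^{g-V}$. Those of the second kind add up to at most $\sum_{k>V}k2^{-k}=(V+2)2^{-V}$.

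(ii) Write $M=M_m$ and $N=N_m$. Let $\Omega_m$ be the set of $\omega\in[1,3]$ such that
\[
|k2^{-M}-\omega k'2^{-N}|<7\cdot2^{-L}
\]
for some integers $(k,k')\neq(0,0)$ with $|k'|<2^N$. As $m$ is large, $k$ and $k'$ must be nonzero and of the same sign, say positive, and $k\leq4k'2^{M-N}$. Each such pair accounts for an interval of length $14\cdot2^{N-L}/k'$. Summing gives $|\Omega_m|\leq56\cdot2^{M+N-L}$.

A quotient $q$ satisfies $|q-\omega|\leq|\bar\omega-\omega|+u+\omega w\leq5\delta_m$. For two quotients,
\[
q'-q=\frac{(u'-u)-q(w'-w)}{1+w'}.
\]
Let $\Lambda=\delta_m2^{-(j-1)L}$. Both $|u'-u|$ and $|w'-w|$ are at most $\Lambda$, which gives the upper bound. Up to errors of at most $\Lambda2^{-L}$, the differences $u'-u$ and $w'-w$ equal $\Lambda k2^{-M}$ and $\Lambda k'2^{-N}$, where $(k,k')\neq(0,0)$ and $|k'|<2^N$. So the numerator is within $5\Lambda2^{-L}$ of $\Lambda(k2^{-M}-\omega k'2^{-N})$, and has absolute value at least $2\Lambda2^{-L}$. This gives the lower bound.
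\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Our set of slopes is
\[
\Theta=\Bigl\{\sum_{m\geq m_0}u_m:u_m\in C_m(L_m-M_m-g_m)\Bigr\}.
\]
Its free binary positions have density $s$, so $\dim_H\Theta=s$.

\medskip\noindent\emph{The first coordinate.}
Fix a sequence $(q_m)$ every tail of which is dense in $[0,1]$. We build nested families of weighted closed intervals. Those of level $m$ have radius $10\delta_m$, and level $m_0$ consists of one interval with center $\frac12$ and weight $1$.

Suppose level $m$ is given, and write $x_I$ for the center of $I$. By averaging, choose $c_m\in[1,2]$ so that the intervals with $x_I+c_m\in\Omega_m$ have total weight at most $|\Omega_m|$, and discard these intervals. Call a remaining interval \emph{left} if $x_I\leq q_m$, and \emph{right} otherwise.
\begin{itemize}
\item The children of a left interval are centered at the points of $x_I+C_m(\lfloor(t-1)L_m\rfloor)$.
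\item The children of a right interval are centered at the points $\frac{\bar\omega+u}{1+w}-c_m$, with the quotients of Lemma \ref{lem:digits}(ii) for $\omega=x_I+c_m$.
\end{itemize}
The children lie in their parent, have gaps longer than $\delta_{m+1}$ between them, and share the weight of the parent equally.

Let $F$ be the limit set. Since $\sum_m|\Omega_m|<\frac12$, the weights define a nonzero measure $\nu$ on $F$ which gives each interval at most its weight. In both cases each block contributes at most $2^{(t-1)L_m}$ choices. Since $L_m=o(W_m)$, the upper box dimension of $F$ is at most $t-1$.

\medskip\noindent\emph{The set.}
Say that $x\in F$ is left or right at stage $m$ if its interval of level $m$ is. If it is right, let $(u,w)$ label its interval of level $m+1$, and put $a_m(x)=\bar\omega+u$ and $a'_m(x)=1+w$. Then
\begin{equation}\label{eq:quotient}
(x+c_m)a'_m(x)=a_m(x)+O(\delta_{m+1}).
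\end{equation}
Let $E$ be the set of $(x,y)\in F\times[0,1]$ such that
\begin{equation}\label{eq:right}
\dist\bigl(ya_m'(x),2^{g_m}\delta_{m+1}\Z\bigr)\geq2^{g_m-2}\delta_{m+1}
\end{equation}
whenever $x$ is right at stage $m$. Then $E$ is compact and $\dim_PE\leq t$. For $\theta\in\Theta$, let $E_\theta$ be the set of $(x,y)\in E$ such that
\begin{equation}\label{eq:left}
y-\theta(x+c_m)\in\delta_m\Z+C_m(L_m-N_m-g_m)+[0,3\delta_{m+1}]
\end{equation}
whenever $x$ is left at stage $m$.

\medskip\noindent\emph{Visibility.}
We claim that $E_\theta\subseteq\Vis_\theta(E)$. Suppose that $(x,y)\in E_\theta$ and $(x',y')\in E$ lie on a line of slope $\theta$, with $x<x'$. At some stage $m$, the point $x$ is left and $x'$ is right. Let $b$ be the number on the left side of \eqref{eq:left}. Then $y'=\theta(x'+c_m)+b$, so \eqref{eq:quotient} gives
\[
y'a_m'(x')=\theta a_m(x')+b\,a'_m(x')+O(\delta_{m+1}).
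\]
After changing $\theta$ and $b$ by $O(\delta_{m+1})$, Lemma \ref{lem:digits}(i) applies to both products. So $y'a'_m(x')$ is within $O(W_{m+1}\delta_{m+1})$ of $2^{g_m}\delta_{m+1}\Z$. Since $2^{g_m}=W_{m+1}^2$, this contradicts \eqref{eq:right}.

\medskip\noindent\emph{The dimension of $E_\theta$.}
For $x\in F$ we build a probability measure $\nu_x$ on the fiber of $E_\theta$ over $x$. We use nested intervals of length $3\delta_m$, starting from $[0,3\delta_{m_0}]$ and again dividing mass equally.
\begin{itemize}
\item If $x$ is left at stage $m$, an interval of length $3\delta_m$ contains a translate of $C_m(L_m-N_m-g_m)+[0,3\delta_{m+1}]$ on which \eqref{eq:left} holds. Its components are the children.
\item If $x$ is right at stage $m$, let $y_0$ be the left endpoint of the interval. For each $u\in C_m(L_m)$, take one child inside $y_0+u+[0,2^{g_m+1}\delta_{m+1}]$ on which \eqref{eq:right} holds.
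\end{itemize}
We always make the leftmost choice, so that $\nu_x$ depends measurably on $x$.

For $W_m<k\leq W_{m+1}$, let $\sigma_k(x)=t-1$ if $x$ is left at stage $m$, and $\sigma_k(x)=v-1$ if it is right. A block at stage $m$ offers $2^{\sigma_k(x)L_m-O(1)}$ choices for the first coordinate and $2^{(v-\sigma_k(x))L_m-O(g_m)}$ choices for the second. In either coordinate, an interval of length $\delta_m2^{-jL_m}$ meets children belonging to only $O(1)$ choices of the first $j$ blocks. For the first coordinate at a right stage this is Lemma \ref{lem:digits}(ii), and in the other cases it is clear. Since $g_m=o(L_m)$, $L_m=o(W_m)$ and $W_m=o(W_{m+1})$, we obtain, uniformly in $x\in F$ and $y$,
\begin{align*}
\log\nu(B(x,2^{-r}))&\leq-\sum_{W_{m_0}<k\leq r}\sigma_k(x)+o(r),\\
\log\nu_x(B(y,2^{-r}))&\leq-\sum_{W_{m_0}<k\leq r}(v-\sigma_k(x))+o(r).
\end{align*}
The numbers $\sigma_k$ with $k\leq r$ are constant on $F\cap B(x,2^{-r})$. So the measure on $E_\theta$ with marginal $\nu$ and fibers $\nu_x$ gives mass at most $2^{-vr+o(r)}$ to balls of radius $2^{-r}$. Hence $\dim_HE_\theta\geq v$.

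We have shown that $\dim_H\mathcal E_v(E)\geq2+t-2v$ and $v\leq\dim_PE\leq t$. Theorem \ref{thm:main} now forces $\dim_PE=t$ and $\dim_H\mathcal E_v(E)=2+t-2v$. The same reasoning applies to $E\times[0,1]^{n-2}$, by \eqref{eq:lift}.
\end{proof}

\section{Ahlfors regular examples}

The previous construction lowers the dimension of part of the set over long ranges of scales. A regular set cannot do this, so it has to clear its lines of sight at every scale. The next proposition supplies a finite pattern that can be iterated. Think of $(\xi,\tau,f)$ and $\eta$ as describing the point $(\xi,f+\eta)$ together with the line of slope $\tau$ through it.

\begin{prop}\label{prop:pattern}
For every $\ve>0$ there are arbitrarily small $\delta>0$ and finite sets $\mathcal A\subseteq[0,1]^3$ and $H\subseteq[0,1]$, with $|\mathcal A|\geq\delta^{\ve-1}$ and $|H|\geq\delta^{\ve-2}$, such that
\begin{enumerate}[label=(\roman*)]
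\item the first coordinates of distinct elements of $\mathcal A$ differ by at least $100\delta$;
\item for distinct elements $((\xi,\tau,f),\eta)$ and $((\xi',\tau',f'),\eta')$ of $\mathcal A\times H$,
\[
|f'+\eta'-f-\eta-\tau(\xi'-\xi)|\geq100\delta\bigl(|\xi'-\xi|+|\tau'-\tau|+\delta\bigr).
\]
\end{enumerate}
\end{prop}

With only $\delta^2$ on the right side of (ii), the existence of $\delta^{-3+2\ve}$ such point-line pairs is Pohoata's theorem on the minimal distance problem \cite{Poh}. We need the stronger separation, which survives perturbations of size $\delta$ in the slopes. The idea of reducing a non-incidence to the positivity of a sum of squares comes from \cite{Poh}, which builds on \cite{HPVZ}, and ultimately from Behrend \cite{Beh}. The additional point here is to interleave the digits of successive scales, so that almost no digit positions are wasted.

\begin{proof}
Fix integers $k\geq2$ and $B\geq40k$, and put
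\[
N=\lfloor B/(20k)\rfloor,\qquad\lambda=B^{-k-1},\qquad\zeta=B^{-k}.
\]
For $a\in\Z^k$, let $P_a(Z)$ be the polynomial of degree less than $k$ with coefficient vector $a$. Write $[a,a']=P_a(\zeta^{-1})P_{a'}(\zeta)$. We treat this as a Laurent polynomial in $\zeta$; its constant term is $a\cdot a'$. To each sequence $a_0,\dots,a_{m-1}\in\{0,\dots,N-1\}^k$ associate the triple
\[
\xi=\sum_j\lambda^jP_{a_j}(\zeta),\qquad\tau=2\sum_j\lambda^jP_{a_j}(\zeta^{-1}),\qquad f=\sum_j\lambda^{2j}|a_j|^2+2\sum_{i<j}\lambda^{i+j}[a_i,a_j].
\]
Let $\mathcal A$ be the set of these triples, and let
\[
H=\Bigl\{B^2\sum_{j<m}\lambda^{2j}e_j:e_j\in\Z,\ 0\leq e_j\leq B^{2k}/8\Bigr\}.
\]
We rescale at the end. The positions $j(k+1)+ik$, with $0\leq i<k$, are all different. So the numbers $\xi$ have distinct expansions in base $B$, and are $\lambda^{m+k}$-separated.

Take two different sequences and put $u_j=a_j'-a_j$. Let $j_0$ be the first index with $u_{j_0}\neq0$, and write $u=u_{j_0}$. Expanding gives
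\[
f'-f-\tau(\xi'-\xi)=\sum_j\lambda^{2j}\bigl(|u_j|^2+2a_j\cdot u_j-2[a_j,u_j]\bigr)+2\sum_{i<j}\lambda^{i+j}\bigl([u_i,a'_j]-[a_j,u_i]\bigr).
\]
Only indices $i,j\geq j_0$ contribute. The right side is therefore $\lambda^{2j_0}\Sigma$, where
\[
\Sigma=\sum_{h\geq0}\sum_{|l|<k}c_{h,l}\lambda^h\zeta^l=\sum_{h\geq0}\sum_{|l|<k}c_{h,l}B^{-h-k(h+l)}
\]
and the integers $c_{h,l}$ satisfy
\[
c_{0,0}=|u|^2,\qquad|c_{1,l}|\leq4N\|u\|_1\leq4N|u|^2,\qquad|c_{h,l}|\leq2(h+1)kN^2.
\]
We sort the terms of $\Sigma$ other than $c_{0,0}$ into three groups.
\begin{itemize}
\item If $h+l<0$, then $h\leq k-2$, so $-h-k(h+l)\geq2$. These terms lie in $B^2\Z$.
\item The term with $(h,l)=(1,-1)$ has absolute value at most $4N|u|^2/B\leq|u|^2/10$.
\item The remaining terms have $h+l=0$ and $h\geq2$, or else $h+l\geq1$. Their absolute values add up to at most
\[
2kN^2\Bigl(\sum_{h\geq2}\frac{h+1}{B^{h}}+\sum_{g\geq1}B^{-kg}\sum_{h\geq0}\frac{h+1}{B^{h}}\Bigr)\leq\frac{12kN^2}{B^2}<\frac1{10}.
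\]
\end{itemize}
Since $1\leq|u|^2\leq kN^2$, it follows that $\Sigma\in B^2\Z+[\frac45,\frac12B^2]$. On the other hand, for $\eta,\eta'\in H$, the number $\lambda^{-2j_0}(\eta'-\eta)$ is within $\frac14$ of $B^2\Z$. Thus
\[
|f'+\eta'-f-\eta-\tau(\xi'-\xi)|\geq\tfrac12\lambda^{2j_0},\qquad\text{while}\qquad|\xi'-\xi|+|\tau'-\tau|=O_{k,B}(\lambda^{j_0}).
\]
If the two sequences coincide and $\eta\neq\eta'$, then the left side of (ii) is $|\eta'-\eta|\geq\lambda^{2m}$.

Divide $\xi$ and $\tau$ by a large constant $C=C(k,B)$, and $f$ and $\eta$ by $C^2$, so that all of them lie in $[0,1]$. Then (i) and (ii) hold with $\delta=c\lambda^m$, for a small constant $c=c(k,B)$. Finally, $|\mathcal A|=N^{km}$ and $|H|\geq(B^{2k}/8)^m$. These have the required size if we choose first $k$, then $B$, and then $m$ sufficiently large.
\end{proof}

We now iterate the pattern under affine maps, as Logunov and Zakharov \cite{LZ} did for the minimal distance problem. At each step, the height $\eta$ is also used to perturb the slope slightly. This lets us steer the final slope to any prescribed value in an interval while the first coordinate stays free.

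\begin{proof}[Proof of Theorem \ref{thm:regular}]
First let $n=2$. Take $\ve$ small, and take $\delta$, $\mathcal A$ and $H$ from Proposition \ref{prop:pattern}, with $\delta$ small in terms of $\ve$. Write $|\mathcal A|=\delta^{-\alpha}$ and $|H|=\delta^{-\beta}$. By the separation properties, $\alpha\in[1-\ve,1]$ and $\beta\in[2-\ve,2]$. Put
\[
\gamma=\frac{t-\alpha}\beta=\frac{t-1}2+O(\ve)\in\Bigl(0,\frac12\Bigr),\qquad w_j=\Bigl\lfloor\frac j{1-\gamma}\Bigr\rfloor,\qquad\chi_j=w_{j+1}-w_j-1\in\{0,1\}.
\]
Call step $j$ \emph{turning} if $\chi_j=1$, and \emph{straight} otherwise. There are $\gamma r+O(1)$ turning steps with $w_j<r$. Fix a map $\omega:H\to\delta\Z\cap[-2,1]$ that takes every value at least $\delta|H|/5$ times.

A \emph{code} consists of an element $a_j=(\xi,\tau,f)\in\mathcal A$ for each $j\geq0$, and an element $\eta_j\in H$ for each turning step $j$. It determines the triples
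\[
(\xi_j,\tau_j,f_j)=\begin{cases}(\xi,\ \tau+\delta\omega(\eta_j),\ f+\eta_j)&\text{if $j$ is turning},\\(\xi,\ 0,\ 4\xi)&\text{if $j$ is straight}.\end{cases}
\]
Let $(x_j,\theta_j,y_j)_{j\geq0}$ be the unique bounded solution of
\[
x_j=\xi_j+\delta x_{j+1},\qquad\theta_j=\tau_j+\delta^{\chi_j}\theta_{j+1},\qquad y_j=f_j+\delta\tau_jx_{j+1}+\delta^{1+\chi_j}y_{j+1}.
\]
Then $0\leq x_j\leq2$, $|\theta_j|\leq2$ and $|y_j|\leq5$. We call $z=(x_0,y_0)$ the point of the code and $\theta_0$ its slope. Let $E$ be the compact set of all such points.

\medskip\noindent\emph{Visibility.}
For two codes, put $G_j=y_j'-y_j-\theta_j(x'_j-x_j)$. Then $|G_j|\leq14$, and the recursion gives
\[
G_j=f'_j-f_j-\tau_j(\xi'_j-\xi_j)+\delta(\tau'_j-\tau_j)x'_{j+1}-\delta^{\chi_j}\theta_{j+1}(\xi'_j-\xi_j)+\delta^{1+\chi_j}G_{j+1}.
\]
Suppose the codes first differ at step $j$, so that $G_0=\delta^{w_j}G_j$. If $j$ is straight, then $|G_j|\geq2|\xi'-\xi|-14\delta\geq\delta$, by Proposition \ref{prop:pattern}(i). If $j$ is turning, then $G_j$ differs from the expression in Proposition \ref{prop:pattern}(ii) by at most $20\delta(|\xi'-\xi|+|\tau'-\tau|+\delta)$, so $|G_j|\geq\delta^2$. In either case,
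\begin{equation}\label{eq:separation}
\delta^{w_j+2}\leq|y_0'-y_0-\theta_0(x_0'-x_0)|\leq14\delta^{w_j}.
\end{equation}
In particular, the point of a code with slope $\theta$ belongs to $\Vis_\theta(E)$.

\medskip\noindent\emph{Regularity.}
For two distinct codes, let $i$ be the first index with $a_i\neq a'_i$, and let $j$ be the first turning step with $\eta_j\neq\eta_j'$. One of these may be infinite. Put $r=\min\{i,w_j\}$. We claim that
\begin{equation}\label{eq:bilip}
|z-z'|\asymp\delta^r,
\end{equation}
with constants depending on $\delta$. Proposition \ref{prop:pattern}(i) gives $|x_0'-x_0|\asymp\delta^i$. Together with \eqref{eq:separation} and $w_{\min\{i,j\}}\geq r$, this gives the upper bound. It also gives the lower bound if $r=i$. Otherwise $j\leq w_j=r<i$, and the lower bound follows from \eqref{eq:separation}.

By \eqref{eq:bilip}, the set $E$ is bi-Lipschitz equivalent to the space of codes with the ultrametric $\delta^r$. A ball of radius $\delta^r$ in that space fixes $r$ of the $a_j$ and $\gamma r+O(1)$ of the $\eta_j$. Its measure under the uniform product measure is comparable to $\delta^{\alpha r+\beta\gamma r}=\delta^{tr}$. So $E$ is Ahlfors $t$-regular.

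\medskip\noindent\emph{Prescribing the slope.}
Let $j_0<j_1<\cdots$ be the turning steps, and write $\tau(a)$ for the second coordinate of $a\in\mathcal A$. The slope of a code is
\[
\tau(a_{j_0})+\sum_{k\geq0}\delta^{k+1}\bigl(\omega(\eta_{j_k})+\tau(a_{j_{k+1}})\bigr).
\]
Fix $a^*\in\mathcal A$ and any $\theta\in\tau(a^*)+[0,\delta]$. Set $a_{j_0}=a^*$, and choose the other $a_j$ independently and uniformly at random. Starting from $b_0=(\theta-\tau(a^*))/\delta\in[0,1]$, define $\omega_k\in\delta\Z$ and $b_{k+1}\in[0,1)$ by
\[
b_k-\tau(a_{j_{k+1}})=\omega_k+\delta b_{k+1}.
\]
Then $\omega_k\in[-2,1]$. Given all the $a_j$, choose the $\eta_{j_k}$ independently and uniformly from the sets $\omega^{-1}(\omega_k)$. The resulting code has slope exactly $\theta$, so the distribution of its point is carried by $\Vis_\theta(E)$. By \eqref{eq:bilip}, it gives a ball of radius $\delta^r$ mass
\[
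\lesssim|\mathcal A|^{-r}(\delta|H|/5)^{-\gamma r}\leq\delta^{(t-\gamma-\ve)r}.
\]
Hence $\dim_H\Vis_\theta(E)\geq t-\gamma-\ve=\frac{t+1}2-O(\ve)$ for every $\theta$ in an interval. This is at least $v$ when $\ve$ is small.

\medskip\noindent\emph{All directions.}
By \eqref{eq:lift}, for every $n$ we now have an Ahlfors $t$-regular set whose visible parts have dimension at least $v$ in a nonempty open set of directions. Finitely many rotations of this open set cover $S^{n-1}$. For each of these rotations take three rotated copies of the set. Place all the copies at points whose connecting lines are pairwise non-parallel. If the copies are scaled down enough, then for each direction $e$ at most one pair of copies is met by a common line parallel to $e$. One of the three copies suited to $e$ is therefore unobstructed. The union of all the copies is Ahlfors $t$-regular and has the required property.
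\end{proof}

\end{document}
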